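\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Zhat}{\widehat\ZZ}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\calB}{\mathcal B}
\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calI}{\mathcal I}
\newcommand{\calO}{\mathcal O}
\newcommand{\calP}{\mathcal P}
\newcommand{\p}{\mathfrak p}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\newcommand{\pg}{{\operatorname{pg}}}
\newcommand{\pmult}{{\operatorname{pm}}}
\newcommand{\defi}[1]{\textsf{#1}}

\newtheorem{thm}{Theorem}[section]
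\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}
\title{Serre's open image theorem and the Szpiro ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an elliptic curve $E$ without complex multiplication over a number field $K$, Serre proved that the Galois representation on the torsion of $E$ has image of finite index in $\GL_2(\Zhat)$. We bound this index in terms of $[K:\QQ]$ and the Szpiro ratio of $E$, that is, the height of $j_E$ divided by the logarithm of the twist-minimal conductor. No assumption is made on the reduction of $E$, which may be potentially good everywhere. It follows that Serre's uniformity question has a positive answer over every number field for which Frey's height conjecture holds, with any constant. The main step shows that when a large prime is exceptional for $E$, the primes of additive, potentially good reduction are negligible compared with the height. Its proof combines an interpolation determinant with Reider's method on a modular surface.
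\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main theorem}
Let $E$ be a non-CM elliptic curve over a number field $K\subseteq\Qbar$. The action of $\Gal_K:=\Gal(\Qbar/K)$ on the $n$-torsion of $E$, and on all of its torsion, gives representations
\[
\rho_{E,n}\colon \Gal_K\to\GL_2(\ZZ/n\ZZ)\qquad\text{and}\qquad \rho_E\colon \Gal_K\to \GL_2(\Zhat).
\]
Serre \cite{Ser72} showed that the image of $\rho_E$ has finite index. His uniformity question is equivalent to asking whether the index can be bounded in terms of $K$ alone. For $K=\QQ$, Zywina \cite{Zyw11} bounded it by a power of $\max\{1,h(j_E)\}$, where $h(j_E)$ is the absolute logarithmic height of the $j$-invariant. We will show that the index can be large only if this height is large \emph{relative to the conductor}.

Call a prime $\p$ of $K$ \defi{essential} for $E$ if no quadratic twist of $E$ over $K_\p$ has good reduction. For $\p\nmid 6$, this means that the Kodaira type is neither $I_0$ nor $I_0^*$. Put
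\[
\nu(E):=\frac{1}{[K:\QQ]}\sum_{\p \text{ essential}}\log N(\p)
\qquad\text{and}\qquad
\sigma(E):=\frac{1+h(j_E)}{1+\nu(E)}.
\]
We call $\sigma(E)$ the \defi{Szpiro ratio} of $E$. When $K=\QQ$ it agrees, up to a factor bounded above and below, with the familiar ratio $\log\max\{|c_4|^3,|c_6|^2\}/\log N$ of a quadratic twist of $E$ of least conductor $N$.

\begin{thm}\label{T:main}
For every integer $d\geq 1$ and real number $\sigma>0$ there is a constant $C(d,\sigma)$ such that
\[
\big[\GL_2(\Zhat):\rho_E(\Gal_K)\big]\leq C(d,\sigma)
\]
for all number fields $K$ with $[K:\QQ]\leq d$ and all non-CM elliptic curves $E/K$ with $\sigma(E)\leq \sigma$.
\end{thm}

For a concrete case, fix $\varepsilon>0$ and consider the non-CM curves $y^2=x^3+ax+b$ with $a,b\in \ZZ$. Suppose that the product of the primes $p$ with $6\nmid \ord_p(4a^3+27b^2)$ is at least $\max\{|a|,|b|\}^{\varepsilon}$. Then the index is bounded in terms of $\varepsilon$.

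The Szpiro ratio is conjectured to be bounded over each number field. So Theorem~\ref{T:main} is expected to cover every non-CM curve over $K$ with a single value of $\sigma$; see \S\ref{SS:application}.

\subsection{Background and overview}
Say that a prime $\ell$ is \defi{exceptional} for $E$ if $\rho_{E,\ell}(\Gal_K)$ does not contain $\SL_2(\FF_\ell)$. For $\ell$ large in terms of $[K:\QQ]$, the image at an exceptional prime lies in a Borel subgroup or in the normalizer of a Cartan subgroup. Over $\QQ$, Mazur \cite{Maz78} dealt with Borel subgroups, and Bilu, Parent and Rebolledo \cite{BP11,BPR13} with split Cartan subgroups. The non-split case is open, even for curves with $j_E\in\ZZ$; see \cite{BBM21} for that problem when $\ell<100$.

The general bounds in the literature grow with the height or with the conductor. Masser and W\"ustholz \cite{MW93} bounded the exceptional primes polynomially in the height and the degree. Zywina's bound for the index was made explicit and extended to number fields by Lombardo \cite{Lom15}. For later work over $\QQ$, see Furio \cite{Fur24} and Bisatt, Furio and Lombardo \cite{BFL26}. The preprint \cite{BL26} approaches uniformity through the Bombieri--Lang conjecture. The model for Theorem~\ref{T:main} is the theorem of Hindry and Silverman \cite{HS88}, which bounds the torsion subgroup of $E(K)$ in terms of the degree and a Szpiro ratio.

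We will deduce Theorem~\ref{T:main} from the following statement about a single prime.

\begin{thm}\label{T:prime}
For every $d\geq 1$ and $\varepsilon>0$ there is a constant $\ell_0(d,\varepsilon)$ with the following property. If a non-CM elliptic curve $E$ over a number field of degree at most $d$ has an exceptional prime $\ell>\ell_0(d,\varepsilon)$, then
\[
1+\nu(E)\leq \varepsilon\, h(j_E).
\]
\end{thm}

Write $\nu(E)=\nu_\pmult(E)+\nu_\pg(E)$, according to whether the reduction is potentially multiplicative or potentially good. The first term is handled by the classical argument with the Tate curve (Lemma~\ref{L:multiplicative}). The difficulty lies in the second.

The primes counted by $\nu_\pg(E)$ are those at which the point defined by $E$ on a modular curve of level $\ell$ meets an elliptic point. There are few elliptic points, so for fixed $\ell$ the theory of heights shows that $\nu_\pg(E)$ is at most a small multiple of $h(j_E)$, plus a constant. But that constant depends on $\ell$, and it may exceed $h(j_E)$. The next proposition has an error term that is only logarithmic in $\ell$. For a squarefree integer $m$, define
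\begin{equation}\label{E:mu}
\mu(m):=\frac23\prod_{q\mid m}\Big(1+\frac{2(\sqrt2-1)}{q+1}\Big)-1,
\end{equation}
where $q$ runs over primes.

\begin{prop}\label{P:key}
Let $m$ be a product of distinct primes congruent to $1$ modulo $12$, with $\mu(m)>0$. There are constants $\ell_1(m)$ and $c(m)$ with the following property. Let $E$ be a non-CM elliptic curve over any number field $K$. Let $\ell>\ell_1(m)$ be a prime for which $\rho_{E,\ell}(\Gal_K)$ lies in a Borel subgroup or in the normalizer of a Cartan subgroup. Then
\[
\mu(m)\,\nu_\pg(E)\leq 14\,h(j_E)+c(m)\log \ell .
\]
\end{prop}

By Dirichlet's theorem, $\mu(m)$ can be made arbitrarily large.

Here is the idea in the Cartan case. An element $\alpha$ of trace $0$ in the Cartan subgroup commutes with Galois up to sign. It therefore defines a congruence between $E$ and a quadratic twist of $E$, as in \cite{CF22}. So $(E,E,\alpha)$ is a point on one of the modular diagonal quotient surfaces of \cite{KS98}. We move this point by all pairs of isogenies whose degrees have product $m$. At a prime counted by $\nu_\pg(E)$, the reduction of $E$ has multiplication by $\ZZ[i]$ or $\ZZ[\zeta_3]$, and this ring is normalized by $\alpha$. This forces our points to come together in large clusters (\S\ref{S:pairs}). Hence any determinant of values of modular forms at these points is highly divisible by the prime, as in the determinant method of Bombieri--Pila and Heath-Brown \cite{BoP89,HB02}.

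In level $1$, a non-zero determinant would require forms whose weight grows with $m$, and nothing would be gained. In level $\ell$, the weight $14$ is enough for every $m$, once $\ell$ is large. We prove this in \S\ref{S:forms} using Reider's method and a theorem of Bakker and Tsimerman. A theorem of Khuri-Makdisi then supplies forms of height $O(\log\ell)$, and the product formula finishes the proof (\S\ref{S:main proof}).

\begin{remark}
Theorem~\ref{T:main} does not answer Serre's question unconditionally. Its constant is not effective, since the small primes are controlled by a theorem of Cadoret and Tamagawa. The dependence on $\sigma$ is also poor, because $\mu(m)$ grows no faster than a power of $\log\log m$.
\end{remark}

\subsection{Serre's question and the conjectures of Frey and Hall}\label{SS:application}
Frey's height conjecture \cite{Fre89} for a number field $K$ predicts a constant $c_K$ such that
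\begin{equation}\label{E:Frey}
h(j_E)\leq c_K\big(1+\log N(\mathfrak f_E)\big)
\end{equation}
for all elliptic curves $E/K$, where $\mathfrak f_E$ is the conductor. This follows from the generalized Szpiro conjecture with an \emph{arbitrary} exponent in place of $6+\varepsilon$. A weak form of Hall's conjecture predicts constants $c,\theta>0$ such that
\begin{equation}\label{E:Hall}
|X^3-Y^2|\geq c|X|^\theta\qquad\text{for all $X,Y\in\ZZ$ with $X^3\neq Y^2$.}
\end{equation}
The following is proved in \S\ref{S:corollary}.

\begin{cor}\label{C:conjectures}\hfill
\begin{enumerate}
\item Suppose that \eqref{E:Frey} holds for $K$ with some constant $c_K$. Then $[\GL_2(\Zhat):\rho_E(\Gal_K)]$ is bounded over all non-CM elliptic curves $E/K$.
\item Suppose that \eqref{E:Hall} holds for some $c,\theta>0$. Then $[\GL_2(\Zhat):\rho_E(\Gal_\QQ)]$ is bounded over all non-CM elliptic curves $E/\QQ$ with $j_E\in\ZZ$. In particular, for large $\ell$ every integral point of $X_{\operatorname{ns}}^+(\ell)$ is a CM point.
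\end{enumerate}
\end{cor}

\section{Primes of bad reduction}\label{S:local}

\subsection{The level structure}\label{SS:setup}
Until the end of the proof of Proposition~\ref{P:key}, we fix a non-CM elliptic curve $E/K$ and a prime $\ell\geq5$ for which one of the two cases below holds. A \defi{basis} of $E[\ell]$ is an isomorphism $\beta\colon\FF_\ell^2\to E[\ell]$. In each case we define a set $\calB$ of pairs of bases.
\begin{itemize}
\item \emph{The Cartan case.} The image of $\rho_{E,\ell}$ normalizes a Cartan subgroup of $\Aut(E[\ell])$. Choose an element $\alpha$ of trace $0$ in that subgroup. It is not a scalar, and $g\alpha g^{-1}=\pm\alpha$ for every $g$ in the normalizer. Let $\calB$ be the set of all pairs $(\beta,\alpha\beta)$.
\item \emph{The Borel case.} There is a Galois-stable subgroup $\Lambda\subseteq E[\ell]$ of order $\ell$. Let $\calB$ be the set of all pairs $(\beta_1,\beta_2)$ for which $\beta_1(1,0)$ and $\beta_2(1,0)$ lie in $\Lambda$.
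\end{itemize}

We will use the following bound of Pazuki \cite[Theorem~1.1]{Paz19}. If $\varphi\colon E\to E'$ is an isogeny over $\Qbar$, then
\begin{equation}\label{E:isogeny height}
h(j_{E'})\leq h(j_E)+12\log\deg\varphi+10.
\end{equation}
Note also that the primes of $K$ dividing a positive integer $n$ contribute at most $\log n$ to $\nu(E)$.

\subsection{Potentially multiplicative reduction}

\begin{lemma}\label{L:multiplicative}
We have $\nu_\pmult(E)\leq \ell^{-1}\big(2h(j_E)+12\log\ell+10\big)+\log \ell$.
\end{lemma}
\begin{proof}
Take $\p\nmid\ell$ with $\ord_\p(j_E)<0$. Over $K_\p$, the curve $E$ is a quadratic twist of a Tate curve.

In the Cartan case, the image of $\rho_{E,\ell}$ has order prime to $\ell$. So $\ell$ divides $\ord_\p(j_E)$, since otherwise the image of inertia would contain an element of order $\ell$.

In the Borel case, the curve $E'=E/\Lambda$ is defined over $K$. Its Tate parameter is either the $\ell$-th power or an $\ell$-th root of that of $E$. So one of $j_E$ and $j_{E'}$ has valuation at most $-\ell$ at $\p$.

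Thus these primes contribute at most $h(j_E)/\ell$ in the first case and at most $(h(j_E)+h(j_{E'}))/\ell$ in the second. Now apply \eqref{E:isogeny height}.
\end{proof}

\subsection{Potentially good reduction}\label{SS:pg}
Let $\p\nmid 6\ell$ be an essential prime with $\ord_\p(j_E)\geq0$, and fix a place of $\Qbar$ above $\p$. We recall some facts from \cite[\S2]{ST68} and \cite[\S5.6]{Ser72}.

The curve $E$ acquires good reduction over an extension of degree at most $6$ of the maximal unramified extension of $K_\p$. Let $R$ be the completed ring of integers of this extension. It is a discrete valuation ring with algebraically closed residue field. Let $\bar E$ be the reduction of $E$ over that residue field. The torsion points of $E$ of order prime to $\p$ are defined over $R$, and we identify them with their reductions. Under this identification, the inertia group at $\p$ acts through a subgroup of $\Aut(\bar E)$.

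\begin{lemma}\label{L:order}
There is a subring $\calO\subseteq\End(\bar E)$, isomorphic to $\ZZ[i]$ or $\ZZ[\zeta_3]$, and an automorphism $\gamma\mapsto\gamma^*$ of $\calO$, such that
\[
(\beta_1,\beta_2)\in\calB\quad\Longleftrightarrow\quad(\gamma\beta_1,\gamma^*\beta_2)\in\calB
\]
for every $\gamma\in\calO$ of norm prime to $\ell$.
\end{lemma}
\begin{proof}
If inertia acted through $\{\pm1\}$, then a quadratic twist of $E$ would have good reduction. So some element of inertia acts as an automorphism $\zeta$ of $\bar E$ of order $3$, $4$ or $6$. Put $\calO=\ZZ[\zeta]$.

In the Borel case, $\Lambda$ is stable under $\zeta$, and hence under $\calO$. We take $\gamma^*=\gamma$.

In the Cartan case, $\alpha\zeta\alpha^{-1}=\pm\zeta$ on $E[\ell]$. If the sign is $+$, take $\gamma^*=\gamma$. If it is $-$, then the trace of $\zeta$ is divisible by $\ell$. So $\zeta$ has order $4$ and $-\zeta=\bar\zeta$, and we take $\gamma^*=\bar\gamma$. Either way $\alpha\gamma=\gamma^*\alpha$ on $E[\ell]$ for all $\gamma\in\calO$, which is the assertion.
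\end{proof}

\section{Isogenous pairs and their reductions}\label{S:pairs}

Fix a product $m$ of distinct primes congruent to $1$ modulo $12$, and assume that $\ell\nmid m$. Let $\calP$ be the set of pairs $P=(C_1,C_2)$ of subgroups of $E(\Qbar)$ with $|C_1||C_2|=m$. To give such a pair is to give, for each prime $q\mid m$, a subgroup of order $q$ together with an index in $\{1,2\}$. The cardinality of $\calP$ is therefore
\[
r:=\prod_{q\mid m}2(q+1).
\]
For $P\in\calP$, let $\varphi_i\colon E\to E_{P,i}:=E/C_i$ be the two quotient maps, with duals $\hat\varphi_i$. They are bijective on $\ell$-torsion. Define a set of pairs of bases of $E_{P,1}[\ell]$ and $E_{P,2}[\ell]$ by
\[
\calB_P:=\big\{(\beta_1,\beta_2):(\hat\varphi_1\beta_1,\ \varphi_2^{-1}\beta_2)\in\calB\big\}.
\]
In the Cartan case, $\calB_P$ consists of the pairs $(\beta,\iota_P\beta)$, where
\[
\iota_P:=\varphi_2\,\alpha\,\hat\varphi_1\colon E_{P,1}[\ell]\xrightarrow{\sim}E_{P,2}[\ell].
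\]
In the Borel case, it consists of the pairs with $\beta_i(1,0)\in\varphi_i(\Lambda)$ for $i=1,2$.

The groups $C_i$ are cyclic and $E$ is non-CM. Hence the $r$ pairs $(j(E_{P,1}),j(E_{P,2}))$ are distinct, and none of their coordinates is $0$ or $1728$.

\begin{lemma}\label{L:clusters}
Let $\p\nmid 6\ell m$ be an essential prime of potentially good reduction, and fix a place of $\Qbar$ above it. There is a partition of $\calP$ into classes with the following properties.
\begin{enumerate}
\item As $P$ runs over a class, the triples $(E_{P,1},E_{P,2},\calB_P)$ have isomorphic reductions.
\item If the classes have cardinalities $s_1,s_2,\ldots$, then $\sum_k\big(\tfrac23 s_k^{3/2}-s_k\big)=r\mu(m)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We work on $\bar E$, with the notation of Lemma~\ref{L:order}. Each prime $q\mid m$ splits in the principal ideal domain $\calO$. Fix a factorization $q=\gamma_q\bar\gamma_q$. The kernels of $\gamma_q$ and $\bar\gamma_q$ are two distinct subgroups of order $q$, which we call \defi{special}. An element of $\calO$ of norm prime to $q$ fixes both of them and permutes the other $q-1$ subgroups of order $q$.

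Take $P=(C_1,C_2)\in\calP$. Let $T_i$ be the set of primes $q$ for which $C_i$ contains a special subgroup of order $q$, and put $T=T_1\sqcup T_2$. The sum of the special subgroups contained in $C_i$ is the kernel of a unique element
\[
\delta_i=\prod_{q\in T_i}\delta_{i,q},\qquad \delta_{i,q}\in\{\gamma_q,\bar\gamma_q\}.
\]
Put $D_i=\delta_i(C_i)$, and let $\psi_i\colon\bar E\to\bar E/D_i$ be the quotient map. The group $D_i$ is a sum of non-special subgroups, and $|D_1||D_2|$ is the product of the primes $q\mid m$ outside $T$.

Since $\psi_i\delta_i$ has kernel $C_i$, we may identify the reduction of $E_{P,i}$ with $\bar E/D_i$ in such a way that $\varphi_i$ reduces to $\psi_i\delta_i$. The reduction of $\calB_P$ is then defined by the condition
\[
\big(\bar\delta_1\hat\psi_1\beta_1,\ \delta_2^{-1}\psi_2^{-1}\beta_2\big)\in\calB.
\]
By Lemma~\ref{L:order} with $\gamma=\bar\delta_1$, this is equivalent to
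\[
\big(\hat\psi_1\beta_1,\ \eta^{-1}\psi_2^{-1}\beta_2\big)\in\calB,\qquad\text{where }\eta:=(\bar\delta_1)^*\,\delta_2.
\]
So the reduced triple depends only on $(T,\eta,D_1,D_2)$. We put two elements of $\calP$ in the same class when these data agree. This gives (i).

The element $\eta$ is a product over $q\in T$ of one factor from each set $\{\gamma_q,\bar\gamma_q\}$. Fix the data $(T,\eta,D_1,D_2)$. For \emph{any} decomposition $T=T_1\sqcup T_2$, there is exactly one choice of $\delta_1$ and $\delta_2$ with $(\bar\delta_1)^*\delta_2=\eta$. The groups $C_i=\delta_i^{-1}(D_i)$ then give the unique element of $\calP$ with these data and this decomposition. Thus the class of $P$ has $2^{|T|}$ elements.

Of the $2(q+1)$ choices that $P$ makes at $q$, exactly four put $q$ in $T$. Therefore
\[
\sum_k s_k^{3/2}=\sum_{P\in\calP}2^{|T|/2}=\prod_{q\mid m}\big(2(q-1)+4\sqrt2\big)=r\prod_{q\mid m}\Big(1+\frac{2(\sqrt2-1)}{q+1}\Big).
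\]
Since $\sum_ks_k=r$, part (ii) follows from \eqref{E:mu}.
\end{proof}

\section{Separating points by modular forms of weight $14$}\label{S:forms}

\subsection{A spanning set of small height}
Consider triples $(A,\omega,\beta)$, where $A$ is an elliptic curve over a $\ZZ[1/6\ell]$-algebra, $\omega$ is a nowhere vanishing invariant differential, and $\beta$ is a basis of $A[\ell]$. There is a unique model $y^2=x^3+ax+b$ with $\omega=dx/2y$. The following are modular forms of level $\ell$, which we call the \defi{generators}:
\begin{itemize}
\item $a$ and $b$, of weights $4$ and $6$;
\item $x(\beta(u))$ and $y(\beta(u))$, of weights $2$ and $3$, for non-zero $u\in\FF_\ell^2$;
\item the slope $\lambda$ of the chord or tangent through $\beta(u)$ and $\beta(u')$, of weight $1$, where $u$, $u'$ and $u+u'$ are non-zero.
\end{itemize}
The slopes satisfy
\begin{equation}\label{E:slope}
\lambda^2=x(\beta(u))+x(\beta(u'))+x(\beta(u+u')).
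\end{equation}
All the generators are regular on the moduli scheme $Y(\ell)$ of pairs $(A,\beta)$, which is a smooth curve over $\ZZ[1/6\ell]$ \cite{KM85}.

The components of $Y(\ell)_\CC$ are indexed by the Weil pairing $\xi$ of $\beta(1,0)$ and $\beta(0,1)$. Write $X_\xi$ for the compactified component; it is a copy of the classical curve $X(\ell)$. Khuri-Makdisi \cite[Theorem~5.1]{Khu12} proved that every holomorphic modular form on $\Gamma(\ell)$ of weight at least $2$ is a polynomial in the generators.

By a \defi{basic form} we mean a form that equals a monomial of weight $14$ in the generators on one component, and is zero on the others. The basic forms supported on $X_\xi$ span the space $M_{14}(X_\xi)$ of all forms of weight $14$ on that component.

Suppose that $(A,\omega,\beta)$ is defined over a number field. For a place $v$ of this field, let $|\cdot|_v$ extend the standard absolute value on $\QQ$, and set
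\[
\|A,\omega\|_v:=\max\big\{|a|_v^{1/4},|b|_v^{1/6}\big\}.
\]

\begin{lemma}\label{L:size}
There is an absolute constant $c_0\geq 1$ such that every basic form $f$ satisfies
\[
|f(A,\omega,\beta)|_v\leq\big(\kappa_v\|A,\omega\|_v\big)^{14},
\]
where $\kappa_v=|\ell|_v^{-1}$ for finite $v$ and $\kappa_v=c_0\ell$ for infinite $v$.
\end{lemma}
\begin{proof}
By the Weierstrass equation and \eqref{E:slope}, it is enough, after enlarging $c_0$, to show that $|x(Q)|_v\leq\kappa_v^2\|A,\omega\|_v^2$ for every point $Q$ of order $\ell$. This inequality is unaffected by scaling $\omega$.

For finite $v$, scale so that $\|A,\omega\|_v=1$. The $\ell$-th division polynomial lies in $\ZZ[a,b][x]$ and has leading coefficient $\ell$. So $|\ell x(Q)|_v\leq1$.

For infinite $v$, take $A=\CC/(\ZZ+\ZZ\tau)$ with $\tau$ in the standard fundamental domain, and $\omega=dz$. Then $\|A,\omega\|_v$ is bounded below, because $g_2$ and $g_3$ have no common zero and are non-zero at the cusp. Also $|\wp(z)|\ll 1+\operatorname{dist}(z,\ZZ+\ZZ\tau)^{-2}$ uniformly in $\tau$. At a point of order $\ell$, this distance is at least $1/\ell$.
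\end{proof}

Choose non-zero invariant differentials $\omega_{P,i}$ on the curves $E_{P,i}$ over $\Qbar$. For basic forms $f$ and $g$, define a function on $\calP$ by
\begin{equation}\label{E:Phi}
\Phi_{f,g}(P):=\sum_{(\beta_1,\beta_2)\in\calB_P}f(E_{P,1},\omega_{P,1},\beta_1)\,g(E_{P,2},\omega_{P,2},\beta_2).
\end{equation}
The rest of this section proves the following.

\begin{prop}\label{P:span}
There is a constant $\ell_1(m)\geq\max\{3,m\}$, depending only on $m$, such that for $\ell>\ell_1(m)$ the functions $\Phi_{f,g}$ span the space of all functions $\calP\to\Qbar$.
\end{prop}

\subsection{Two geometric tools}
The first is a form of Reider's theorem \cite{Rei88} due to Beltrametti and Sommese \cite{BS91}. We recall its short proof; the standard facts it uses can be found in \cite{Laz97}.

\begin{lemma}\label{L:Reider}
Let $S$ be a smooth projective complex surface, and let $L$ be a nef divisor on $S$ with $L^2>4r$. Suppose that $r$ distinct points of $S$ fail to impose independent conditions on $H^0(S,K_S+L)$. Then one of them lies on an irreducible curve $D$ with $L\cdot D\leq 2r$.
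\end{lemma}
\begin{proof}
Let $W$ be a minimal subset of the points that fails to impose independent conditions. It has the Cayley--Bacharach property for $K_S+L$. So there is a vector bundle $\calF$ of rank $2$ and an exact sequence
\[
0\to\calO_S\to\calF\to\calI_W(L)\to0.
\]
We have $c_1(\calF)^2-4c_2(\calF)=L^2-4|W|>0$. By Bogomolov's theorem, $\calF$ has a saturated invertible subsheaf $\calO_S(L-D)$ with $(L-2D)\cdot H>0$ for every ample $H$. Such a subsheaf cannot lie in $\calO_S$, so it maps non-trivially to $\calI_W(L)$. We may thus take $D$ to be an effective divisor containing $W$.

Computing $c_2(\calF)$ from this subsheaf gives $(L-D)\cdot D\leq r$. Since $L$ is nef, we have $2L\cdot D\leq L^2$. The Hodge index theorem then gives $D^2\leq(L\cdot D)^2/L^2\leq\frac12L\cdot D$. Hence $L\cdot D\leq2r$. As $L$ is nef, the same bound holds for each component of $D$.
\end{proof}

The second is the function field analogue of the Frey--Mazur conjecture.

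\begin{thm}[Bakker--Tsimerman \cite{BT16}]\label{T:BT}
For every $n$ there is a constant $M_n$ with the following property. Let $C$ be a smooth connected quasi-projective complex curve of gonality at most $n$, and let $\ell>M_n$ be a prime. If two non-isotrivial elliptic curves over $C$ have isomorphic $\ell$-torsion local systems, then they are isogenous.
\end{thm}

\subsection{Proof of Proposition~\ref{P:span}}
We embed $\Qbar$ in $\CC$ and work over $\CC$. Take $\ell_1(m)=\max\{m,4r,M_{4r}\}$. Let $U=\PP^1-\{0,1728,\infty\}$ and $G=\SL_2(\FF_\ell)/\{\pm I\}$, and fix a primitive $\ell$-th root of unity $\xi$. Each map $j\colon X_\xi\to\PP^1$ is a Galois cover with group $G$ that is \'etale over $U$.

\medskip
\noindent\textbf{Step 1: the surface.}
In the Cartan case, every $\iota_P$ raises the Weil pairing to the power $e=m\det\alpha$. Put $X=X_\xi$ and $X'=X_{\xi^e}$, and let $\Gamma\subseteq G\times G$ be the diagonal. In the Borel case, put $X=X'=X_\xi$ and $\Gamma=B\times B$, where $B\subseteq G$ is the upper triangular subgroup.

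Let $Z=(X\times X')/\Gamma$. The finite map $Z\to\PP^1\times\PP^1$ is \'etale over $U\times U$. Let $S\to Z$ be a resolution of singularities that is an isomorphism over $U\times U$. In the Borel case we take $S=Z=X_0(\ell)\times X_0(\ell)$. Let $L$ be the pullback to $S$ of a divisor of bidegree $(1,1)$. It is nef, and
\[
L^2=2[G\times G:\Gamma]>\ell>4r.
\]

For $P\in\calP$, the members of $\calB_P$ that lie on $X\times X'$ give a single $\Gamma$-orbit. So they define a point $z_P\in S$ lying over $U\times U$. These $r$ points are distinct, since their images in $U\times U$ are.

\medskip
\noindent\textbf{Step 2: no irreducible curve $D\subseteq S$ with $L\cdot D\leq2r$ passes through a point $z_P$.}
In the Borel case, every curve on $S$ dominates one of the two factors. So $L\cdot D\geq\ell+1>2r$.

Now consider the Cartan case, and suppose that $D$ is such a curve through $z_P$. Fix an elliptic curve $\calE$ over $U$ whose $j$-invariant is the coordinate on $U$. The monodromy group of $\calE[\ell]$ is $\SL_2(\FF_\ell)$. Over $U\times U$, the surface $S$ is the quotient by $\pm1$ of the finite \'etale scheme of isomorphisms, with multiplier $e$, between the two pullbacks of $\calE[\ell]$.

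Normalize the part of $D$ lying over $U\times U$, and pass to a connected \'etale cover of degree at most $2$. We obtain a smooth curve $C$, two maps $j_1,j_2\colon C\to U$ of degree at most $4r$, and an isomorphism
\[
\iota\colon\calE_1[\ell]\xrightarrow{\sim}\calE_2[\ell],\qquad\text{where }\calE_i=j_i^*\calE.
\]
The maps $j_i$ are not both constant. At some point of $C$, the triple $(\calE_1,\calE_2,\iota)$ specializes to $(E_{P,1},E_{P,2},\pm\iota_P)$.

The group $\SL_2(\FF_\ell)$ is generated by elements of order $\ell$, so it has no proper subgroup of index less than $\ell$. Since $\ell>4r$, the monodromy group of $\calE_i[\ell]$ is $\SL_2(\FF_\ell)$ whenever $j_i$ is non-constant. It is trivial when $j_i$ is constant. The existence of $\iota$ thus shows that both $j_i$ are non-constant.

The gonality of $C$ is at most $4r$, so Theorem~\ref{T:BT} gives an isogeny $\psi\colon\calE_1\to\calE_2$. We may assume that $\psi$ is not divisible by $\ell$. By Schur's lemma, $\psi$ acts on $\calE_1[\ell]$ as a non-zero multiple of $\iota$. Specializing, we find an isogeny $\psi_P\colon E_{P,1}\to E_{P,2}$ that acts on $\ell$-torsion as a non-zero multiple of $\iota_P$. Then $\hat\varphi_2\psi_P\varphi_1$ is an endomorphism of $E$ that acts on $E[\ell]$ as a non-zero multiple of $m\alpha$. This is impossible, because $\End(E_\CC)=\ZZ$ and $\alpha$ is not a scalar.

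\medskip
\noindent\textbf{Step 3: conclusion.}
By Step 2 and Lemma~\ref{L:Reider}, the points $z_P$ impose independent conditions on $H^0(S,K_S+L)$. Fix $P_0\in\calP$. Choose a section that is non-zero at $z_{P_0}$ and vanishes at every other $z_P$.

Pull this section back along the rational map $X\times X'\dashrightarrow S$, which is defined outside a finite set. The pullback extends across that set, and gives a $\Gamma$-invariant element
\[
\Psi\in H^0\big(X,\Omega^1_X\otimes j^*\calO(1)\big)\otimes H^0\big(X',\Omega^1_{X'}\otimes j^*\calO(1)\big).
\]
The sheaf $\Omega_X^1$ is that of cusp forms of weight $2$, and $j^*\calO(1)$ is that of modular forms of weight $12$. So we may regard $\Psi$ as a $\Gamma$-invariant element of $M_{14}(X)\otimes M_{14}(X')$. The map to $S$ is \'etale over $U\times U$. Hence $\Psi$ is non-zero above $z_{P_0}$ and vanishes above the other $z_P$.

Write $\Psi=\sum_kc_k\,f_k\otimes g_k$, with $f_k$ and $g_k$ basic forms supported on $X$ and $X'$ respectively. By $\Gamma$-invariance, $\sum_kc_k\Phi_{f_k,g_k}(P)$ is a positive integer multiple of the value of $\Psi$ at a point above $z_P$. So this function on $\calP$ is supported exactly at $P_0$. The functions $\Phi_{f,g}$ therefore span over $\CC$, and hence over $\Qbar$.\qed

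\section{Proofs of Proposition~\ref{P:key} and Theorems~\ref{T:prime} and~\ref{T:main}}\label{S:main proof}

We start with the usual local estimate of the determinant method.

\begin{lemma}\label{L:determinant}
Let $R$ be a complete discrete valuation ring with uniformizer $\pi$. Take power series $F_1,\ldots,F_s\in R[[t_1,t_2]]$ and points $w_1,\ldots,w_s\in(\pi R)^2$. Then
\[
\ord_\pi\det\big(F_i(w_k)\big)\geq\tfrac23s^{3/2}-s.
\]
\end{lemma}
\begin{proof}
By multilinearity, the determinant is a convergent $R$-linear combination of determinants in which the $F_i$ are replaced by $s$ distinct monomials. Each of these has valuation at least the sum of the degrees of the monomials. There are at most $(n+1)^2$ monomials of degree at most $n$, so the $i$-th smallest degree is at least $\sqrt i-1$. Finally, $\sum_{i=1}^s\sqrt i\geq\frac23s^{3/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:key}]
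By Proposition~\ref{P:span}, there are functions $\Phi_1,\ldots,\Phi_r$ of the form \eqref{E:Phi} such that
\[
\Delta:=\det\big(\Phi_i(P)\big)_{1\leq i\leq r,\ P\in\calP}\neq0.
\]
Let $K'\supseteq K(E[\ell m])$ be a number field over which all the differentials $\omega_{P,i}$ are defined. For a place $v$ of $K'$, put $n_v=[K'_v:\QQ_v]/[K':\QQ]$ and
\[
\Delta_v:=|\Delta|_v\prod_{P\in\calP}\ \prod_{i=1,2}\|E_{P,i},\omega_{P,i}\|_v^{-14}.
\]
The number $\Delta_v$ does not depend on the choice of differentials.

For any $(A,\omega)$ over $K'$, we have
\[
\sum_vn_v\log\|A,\omega\|_v=\tfrac1{12}h([a^3:b^2])=\tfrac1{12}h(j_A)+O(1).
\]
So the product formula and \eqref{E:isogeny height} give
\begin{equation}\label{E:global}
-\sum_vn_v\log\Delta_v\leq\tfrac73\,r\,h(j_E)+O_m(1).
\end{equation}
We now bound each $\Delta_v$ from above.

\medskip
\noindent\textbf{Case 1:} $v$ lies over an essential prime $\p\nmid6\ell m$ of potentially good reduction.

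Let $R$ be as in \S\ref{SS:pg}, with uniformizer $\pi$. All the curves $E_{P,i}$ extend to elliptic curves over $R$ with $R$-rational $\ell$-torsion. To compute $\Delta_v$, we may take each $\omega_{P,i}$ to be a generator of the module of invariant differentials over $R$. Then $\|E_{P,i},\omega_{P,i}\|_v=1$.

Consider one class of the partition in Lemma~\ref{L:clusters}, say with $s$ elements. Identify the reductions of its triples with a single triple $(\bar A_1,\bar A_2,\bar\calB)$. Choose bases of $\bar A_1[\ell]$ and $\bar A_2[\ell]$. For each $P$ in the class, they lift uniquely to bases $\beta_{P,1}$ and $\beta_{P,2}$. This gives $s$ points
\[
w_P=\big((E_{P,1},\beta_{P,1}),(E_{P,2},\beta_{P,2})\big)\in\big(Y(\ell)\times Y(\ell)\big)(R)
\]
with the same reduction. Moreover,
\[
\calB_P=\big\{(\beta_{P,1}g_1,\beta_{P,2}g_2):(g_1,g_2)\in\Sigma\big\}
\]
for a subset $\Sigma\subseteq\GL_2(\FF_\ell)^2$ that is determined by $\bar\calB$, and so does not depend on $P$.

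It follows that, on this class, $\Phi_i(P)$ is the value at $w_P$ of a fixed form of weight $(14,14)$ that is regular on $Y(\ell)_R\times_R Y(\ell)_R$. This scheme is smooth of relative dimension $2$. So its completed local ring at the common reduction is $R[[t_1,t_2]]$. Trivialize the line bundle of forms of weight $(14,14)$ over this ring. We get
\[
\Phi_i(P)=u_PF_i(w_P),\qquad\text{with }u_P\in R^\times,\quad F_i\in R[[t_1,t_2]],\quad w_P\in(\pi R)^2.
\]
By Lemma~\ref{L:determinant}, every $s\times s$ minor of $(\Phi_i(P))$ formed from the columns of this class has valuation at least $\frac23s^{3/2}-s$.

Expand $\Delta$ by Laplace's rule along the classes. Lemma~\ref{L:clusters}(ii) gives $\ord_\pi\Delta\geq r\mu(m)$. Since $\ord_\p(\pi)\geq1/6$, we conclude that
\[
-\sum_{v\mid\p}n_v\log\Delta_v\geq\frac{r\mu(m)}6\cdot\frac{\log N(\p)}{[K:\QQ]}.
\]

\noindent\textbf{Case 2:} $v$ is any other place.

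The sum \eqref{E:Phi} has at most $\ell^8$ terms. By Lemma~\ref{L:size}, we have $\Delta_v\leq|\ell|_v^{-28r}$ for finite $v$, and $\Delta_v\leq r!\,\big(\ell^8(c_0\ell)^{28}\big)^r$ for infinite $v$. So the sum of $n_v\log\Delta_v$ over these places is at most $O_m(\log\ell)$.

\medskip
Combining the two cases with \eqref{E:global}, we obtain
\[
\frac{r\mu(m)}6\big(\nu_\pg(E)-\log(6\ell m)\big)\leq\tfrac73\,r\,h(j_E)+O_m(\log\ell).
\]
Multiplying by $6/r$ gives the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:prime}]
Let $\ell>60d+1$ be exceptional for $E$. By \cite[\S2]{Ser72}, either $\rho_{E,\ell}(\Gal_K)$ lies in a Borel subgroup or in the normalizer of a Cartan subgroup, or its image in $\PGL_2(\FF_\ell)$ is $A_4$, $S_4$ or $A_5$.

The last possibility does not occur. Indeed, $E$ becomes semistable over an extension of $\QQ_\ell$ with ramification index at most $12d$. By a result of Serre recorded in the introduction of \cite{Maz77}, the projective image of inertia then contains an element of order at least $(\ell-1)/(12d)>5$.

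The sum of $1/q$ over the primes $q\equiv1\pmod{12}$ diverges. So we can choose $m$, depending only on $\varepsilon$, with $\mu(m)\geq28/\varepsilon$. For $\ell>\ell_1(m)$, Proposition~\ref{P:key} and Lemma~\ref{L:multiplicative} give
\begin{equation}\label{E:almost}
1+\nu(E)\leq\Big(\frac\varepsilon2+\frac2\ell\Big)h(j_E)+O_\varepsilon(\log\ell).
\end{equation}

Masser and W\"ustholz \cite{MW93} proved that every exceptional prime satisfies $\ell\leq c\max\{d,h(j_E)\}^\gamma$, where $c$ and $\gamma$ are absolute constants. So $h(j_E)\geq(\ell/c)^{1/\gamma}$ as soon as $\ell>cd^\gamma$. The right side of \eqref{E:almost} is therefore at most $\varepsilon h(j_E)$ when $\ell$ is large in terms of $d$ and $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
In this proof, ``bounded'' means bounded in terms of $d$ and $\sigma$. Put $\ell_0=\max\{5,\ell_0(d,1/\sigma)\}$. If $E$ had an exceptional prime $\ell>\ell_0$, then Theorem~\ref{T:prime} would give $\sigma(E)>\sigma$. So
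\[
\rho_{E,\ell}(\Gal_K)\supseteq\SL_2(\FF_\ell)\qquad\text{for all }\ell>\ell_0.
\]
To pass from this to the index, we follow the argument of \cite[\S5]{Zyw11}.

For the small primes we use Cadoret and Tamagawa \cite[Theorem~1.1]{CT13}. Applied to a model of $\calE\to U$ over $\QQ$, their theorem bounds the index of the $\ell$-adic image of every non-CM fibre over a point of degree at most $d$, in terms of $\ell$ and $d$. The curve $E$ is a quadratic twist of the base change of such a fibre. So for $\ell\leq\ell_0$, its $\ell$-adic image has bounded index in $\GL_2(\ZZ_\ell)$.

Let $n$ be the product of the primes $\ell\leq\ell_0$, and let $K_1=K(E[n])$. Let $H\subseteq\SL_2(\Zhat)$ be the closed commutator subgroup of $\rho_E(\Gal_{K_1})$, and let $H_\ell$ be its image in $\SL_2(\ZZ_\ell)$.

Suppose that $\ell\leq\ell_0$. Then $H_\ell$ is a pro-$\ell$ group. The group $\GL_2(\ZZ_\ell)$ has only finitely many open subgroups of a given index, and the commutator subgroup of each is open in $\SL_2(\ZZ_\ell)$. So $H_\ell$ has bounded index in $\SL_2(\ZZ_\ell)$.

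Suppose that $\ell>\ell_0$. Then $\ell\nmid[K_1:K]$, so $\rho_{E,\ell}(\Gal_{K_1})$ contains every element of order $\ell$ in $\SL_2(\FF_\ell)$. It thus contains the perfect group $\SL_2(\FF_\ell)$. By \cite[IV-23, Lemma~3]{Ser68}, we have $H_\ell=\SL_2(\ZZ_\ell)$.

The image of $H$ in $\prod_{\ell\leq\ell_0}H_\ell$ is the whole product, because the factors are pro-$\ell$ groups for distinct primes. Now adjoin the remaining primes in increasing order. For $\ell>\ell_0$, the finite quotients of $\prod_{q<\ell}H_q$ have order prime to $\ell$. Every non-trivial finite quotient of $\SL_2(\ZZ_\ell)$ has order divisible by $\ell$. By Goursat's lemma, and since $H$ is closed, we get $H=\prod_\ell H_\ell$.

Finally, $\det\circ\rho_E$ is the cyclotomic character, whose image has index at most $d$ in $\Zhat^\times$. Therefore
\[
\big[\GL_2(\Zhat):\rho_E(\Gal_K)\big]\leq d\prod_{\ell\leq\ell_0}\big[\SL_2(\ZZ_\ell):H_\ell\big],
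\]
and the right side is bounded.
\end{proof}

\section{The conjectures of Frey and Hall}\label{S:corollary}

We now prove Corollary~\ref{C:conjectures}. By Theorem~\ref{T:main}, it is enough in each part to bound $\sigma(E)$.

\medskip
\noindent(i) Fix a finite set $V$ of primes of $K$, containing those above $6$, such that the ring of $V$-integers is a principal ideal domain. Given $E/K$, consider the primes outside $V$ that are bad for $E$ but not essential. Let $t$ generate their product in this ring.

The quadratic twist $E'$ of $E$ by $t$ has good reduction at every non-essential prime outside $V$. Its conductor exponents are at most $2$ outside $V$, and they are bounded in terms of $K$ on $V$. Hence
\[
\log N(\mathfrak f_{E'})\leq2[K:\QQ]\,\nu(E)+O_K(1).
\]
Since $j_{E'}=j_E$, applying \eqref{E:Frey} to $E'$ shows that $\sigma(E)\ll_K1$.

\medskip
\noindent(ii) Let $E/\QQ$ be non-CM with $j_E\in\ZZ$, and let $N$ be the product of its essential primes. Write
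\[
j_E=au^3\qquad\text{and}\qquad j_E-1728=bw^2
\]
in non-zero integers, with $a$ cubefree and $b$ squarefree. At a prime that is not essential, the valuation of $j_E$ is divisible by $3$ and that of $j_E-1728$ is even. So every prime dividing $ab$ is essential, which gives $|a|\leq N^2$ and $|b|\leq N$.

The integers $X=abu$ and $Y=ab^2w$ satisfy $X^3-Y^2=1728a^2b^3$. By \eqref{E:Hall}, we have $c|X|^\theta\leq1728N^7$. Since $|j_E|\leq|X|^3$, it follows that $h(j_E)\ll_{c,\theta}1+\log N$. So $\sigma(E)$ is bounded.

For the last assertion, a non-CM rational point of $X_{\operatorname{ns}}^+(\ell)$ comes from a curve $E/\QQ$ whose index is at least $\ell(\ell-1)/2$. So for large $\ell$, no such point has $j_E\in\ZZ$.\qed

\end{document}
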